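# The Burer–Monteiro rank threshold for $\mathbb Z_2$ synchronization at constant signal-to-noise ratio is $n^{2/5}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Known benign-landscape theorems for $\mathbb Z_2$ synchronization need either exact recovery or factorization rank about $\sqrt{2n}$. We determine the order of the rank needed at every fixed signal-to-noise ratio, where exact recovery is impossible. For rank at least $Kn^{2/5}$, every second-order critical point solves the semidefinite relaxation. For rank at most $cn^{2/5}$, no point does. We also prove two predictions from statistical physics: Hastings' $n^{2/5}$ law for the rank of the solution, and the Javanmard–Montanari–Ricci-Tersenghi formulas for its estimation error. The main new tool is a deterministic landscape criterion that does not require a tight relaxation.

## 1. Introduction

Let $z\in\{\pm1\}^n$. Let $W$ be a GOE matrix, with entries of variance $1/n$ off the diagonal and $2/n$ on it. We observe
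$$C=\frac\lambda n zz^\top+W .$$
Write $\mathcal E_n=\{X\succeq0: X_{ii}=1\text{ for all }i\}$. The semidefinite relaxation and its rank-$r$ Burer–Monteiro factorization are
$$\mathrm{SDP}(C)=\max_{X\in\mathcal E_n}\langle C,X\rangle,\qquad (\mathrm{BM}_r):\quad \max_{Y\in\mathbb R^{n\times r},\ YY^\top\in\mathcal E_n}\langle C,YY^\top\rangle .$$
As in [1], we call $(\mathrm{BM}_r)$ *benign* if $YY^\top$ solves the SDP for every second-order critical point (SOCP) $Y$.

The convex function $\mathrm{SDP}(\cdot)$ is differentiable almost everywhere, so the optimizer $X^*$ is almost surely unique. Its rank is at most $\sqrt{2n}$ [2].

### Previous results

**Exact recovery.** For $\lambda^2\ge(2+\delta)\log n$, McRae, Abdalla, Bandeira and Boumal [1] proved that $(\mathrm{BM}_r)$ is benign for large constant $r$. McRae [3] improved this to $r=2$. The deterministic criteria in this line of work [1, 3–6] all require a tight relaxation.

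**Without tightness.** For almost every $C$, the landscape is benign when $r(r+1)/2>n$ [7]. For general costs this cannot be substantially improved [8]. For smaller $r$, every SOCP is within $O(n\|C\|/r)$ of the optimal value [9]. To my knowledge, no exact guarantee with $r=o(\sqrt n)$ was known for any fixed $\lambda$.

**The SDP at fixed $\lambda$.** Montanari and Sen [10] proved that $\mathrm{SDP}(C)/n$ tends to $2$ for $\lambda\le1$ and stays above $2$ for $\lambda>1$. Javanmard, Montanari and Ricci-Tersenghi [11] predicted the limiting estimation error by the non-rigorous cavity method. For $\lambda=0$, Hastings [12] and Aspelmeier and Moore [13] argued on physical grounds that $X^*$ has rank of order $n^{2/5}$. Optimal ranks are also the subject of the recent preprint [14], whose full text I have not seen.

### New results

For $q\in[0,1)$ and $b\ge0$, put $a=\sqrt{1-q}$. Let $f:\mathbb R\to(-1,1)$ be the inverse of $t\mapsto t\,(b+a/\sqrt{1-t^2})$. For $h\sim N(\mu,q)$ define
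$$u=f(h),\quad s=\sqrt{1-u^2},\quad w=s/a,\quad \rho=1/w,\quad \chi=\mathbb E w .$$
Thus $h=(b+\rho)u$. After Gaussian integration by parts, the equations of [11] read
$$\mu=\lambda\,\mathbb Eu,\qquad q=\mathbb Eu^2,\qquad b=\chi-\mathbb Ef'(h).\tag{1}$$
For $\lambda\le1$ take $\mu=q=b=0$, so that $u=0$ and $w=\rho=\chi=1$. For $\lambda>1$ take a solution with $\mu,q,b>0$, which exists by Lemma 4. In both cases $\mathbb Ew^2=1$. Put $\mathcal P(\lambda)=\mathbb E\rho+\chi$.

**Theorem 1.** Fix $\lambda\ge0$. There are constants $c,K>0$ depending only on $\lambda$, and a random vector $u\in\mathbb R^n$ on an extension of the probability space, with the $z_iu_i$ independent copies of $f(h)$, such that the following hold with probability tending to one.

* **(a)** $(\mathrm{BM}_r)$ is benign for every $r\ge Kn^{2/5}$.
* **(b)** $cn^{2/5}<\operatorname{rank}X^*\le Kn^{2/5}$. So for $r\le cn^{2/5}$, no feasible point of $(\mathrm{BM}_r)$ solves the SDP.
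* **(c)** For every $r\ge2$ and every SOCP $Y$, with $\bar r=\min(r,n^{2/5})$, each of
$$\mathcal P(\lambda)-\frac{\langle C,YY^\top\rangle}{n},\qquad \frac{\|YY^\top-uu^\top\|_F^2}{n^2},\qquad \frac1{\operatorname{rank}Y}$$
lies in $[c/\bar r,\,K/\bar r]$. In particular, $\mathrm{SDP}(C)=n\mathcal P(\lambda)-\Theta(n^{3/5})$.

**Corollary 2** (the prediction of [11]). Let $\lambda>1$ and let $v$ be a unit top eigenvector of $X^*$. Then, in probability,
$$\frac{\langle v,z\rangle^2}{n}\to\frac{\mu^2}{\lambda^2q},\qquad \frac{|\langle \operatorname{sign}v,z\rangle|}{n}\to1-2\,\mathbb P(h<0).$$
The same holds with $YY^\top$ in place of $X^*$, uniformly over SOCPs, if $r\to\infty$ at any rate.

The deterministic criterion applies to every symmetric cost matrix. By SDP duality there is a diagonal $\Lambda^*$ with
$$S^*=\Lambda^*-C\succeq0,\qquad S^*X^*=0,\qquad \operatorname{tr}\Lambda^*=\mathrm{SDP}(C).$$
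Let $\sigma_1\le\dots\le\sigma_n$ be the eigenvalues of $S^*$, and let $\Delta=\lambda_{\max}(C)-\lambda_{\min}(C)$.

**Theorem 3.** Let $C$ be any symmetric matrix and $Y$ an SOCP of $(\mathrm{BM}_r)$. Let $x_1\ge x_2\ge\cdots$ be the eigenvalues of $X=YY^\top$. For $0\le k<\min(n,r-2)$,
$$(r-k-2)\big(\mathrm{SDP}(C)-\langle C,X\rangle\big)\le\Delta\sum_{j>k}x_j .\tag2$$
If $(r-k-2)\,\sigma_{k+1}>\Delta$ for some such $k$, then $(\mathrm{BM}_r)$ is benign.

Replacing $C$ by $-S^*$ gives the sufficient condition $r>k+2+\sigma_n/\sigma_{k+1}$. For $k=1$ this is the sharp criterion of [5], up to an additive constant.

Theorem 3 also explains the exponent. If $S^*$ has a square-root spectral edge, then $\sigma_k\approx(k/n)^{2/3}$, which exceeds $1/k$ once $k\gg n^{2/5}$. The difficulty is that $\Lambda^*$ consists of $n$ parameters adapted to $W$. We construct an explicit approximate certificate (§3–4), analyse it (§5–6), and transfer its edge bound to $S^*$ (§7).

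**Conventions.** Conjugating by $\operatorname{diag}(z)$, we assume $z=\mathbf 1$. Put
$$\varepsilon=n^{-2/5}.$$
Constants $c,K$, and those in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $\lambda$. The notation $\tilde O$ also hides powers of $\log n$. Random estimates hold with probability tending to one; "very high probability" means $1-n^{-\omega(1)}$. Vector errors are measured in the Euclidean norm $|\cdot|$ and matrix errors in the operator norm $\|\cdot\|$. We write $Y_i$ for the rows of $Y$, and $N_A(t)$ for the number of eigenvalues of $A$ that are at most $t$.

## 2. Proof of Theorem 3

Put $S=\operatorname{ddiag}(CX)-C$, where $\operatorname{ddiag}$ keeps only the diagonal. Second-order criticality means that $SY=0$, and that $\langle S,\dot Y\dot Y^\top\rangle\ge0$ whenever $\dot Y_i\perp Y_i$ for all $i$. The matrix $D=S-S^*$ is diagonal, and the optimality gap is
$$g=\langle S^*,X\rangle=-\operatorname{tr}D=-\langle S,X^*\rangle .$$

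Let $\ell=r-k$, and let $\Pi$ project onto the $\ell$ lowest eigenvectors of $Y^\top Y$. Set $T=Y\Pi Y^\top$. Then $0\preceq T\preceq X$, $ST=0$ and $\operatorname{tr}T=\sum_{j>k}x_j$.

We use a random tangent direction, as in [1, 9], but confined to this trailing space. Take independent $\alpha\sim N(0,\Pi)$ and $v\sim N(0,X^*)$, and set
$$\dot Y_i=v_i\big(\alpha-\langle\alpha,Y_i\rangle Y_i\big).$$
Then $\mathbb E\langle \dot Y_i,\dot Y_j\rangle=X^*_{ij}(\ell-T_{ii}-T_{jj}+T_{ij}X_{ij})$. Let $N=X^*\circ X\circ T$ be the entrywise product. Since $(SX^*)_{ii}=D_{ii}$, we get
$$0\le-\ell g-2\langle D,T\rangle+\langle S,N\rangle .$$
Here $-\langle D,T\rangle=\langle S^*,T\rangle\le g$. Also $N\succeq0$ has the same diagonal as $T$, so
$$\langle S,N\rangle=\langle S,N-T\rangle=\langle C,T-N\rangle\le\Delta\operatorname{tr}T.$$
This proves (2).

The trace rearrangement inequality gives $g\ge\sum_j\sigma_jx_j\ge\sigma_{k+1}\operatorname{tr}T$. If $(\ell-2)\sigma_{k+1}>\Delta$, then (2) forces $\operatorname{tr}T=0$, and hence $g=0$. ∎

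## 3. The scalar equations

**Lemma 4.** For $\lambda>1$, (1) has a solution with $\mu,b>0$ and $0<q<1$. Every such solution satisfies $\mathbb Ef'(h)^2<1$ and, for some $\nu\in\mathbb R$,
$$\lambda\,\mathbb E[w(1-\nu u)^2]<1.\tag3$$

*Proof.* Put $\kappa=1/(bs^2+\rho)\le w$. Differentiating in $h$ gives
$$f'=\frac1{b+a/s^3}=\kappa s^2,\qquad w'=-wu\kappa,\qquad (wu)'=w\kappa(2s^2-1).$$

*Existence.* Fix $(q,b)\in(0,1)\times[0,1]$. Since $u^2\le h^2/(h^2+a^2)$, Jensen's inequality gives $\mathbb Eu^2<q$ at $\mu=0$. As $\mu$ increases, $\mathbb Eu^2$ increases strictly to $1$. So $\mathbb Eu^2=q$ defines a continuous function $\mu(q,b)>0$.

Put $F=\chi-\mathbb Ef'-b$ and $L=\mu/\mathbb Eu$. Then:

* $F>0$ at $b=0$. Also $F<0$ at $b=1$, because $\chi\le1$.
* As $q\to1$, the bound $1=\mathbb Ew^2\ge\mathbb E(h^2+a^2)^{-1}$ forces $\mu\to\infty$. So $L\to\infty$ uniformly in $b$.
* As $q\to0$, we have $\mu\to0$, $F\to-b^2/(1+b)$ and $L\to1+b$, uniformly in $b$.

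Choose $q_+$ with $L>\lambda$ on $\{q=q_+\}$. Choose $q_-<q_+$ so small that $L<\lambda$ at the zeros of $F$ on $\{q=q_-\}$. For large $M$, the Poincaré–Miranda theorem applies on $[q_-,q_+]\times[0,1]$ to
$$F\qquad\text{and}\qquad L-\lambda-M|F|\,\frac{q_+-q}{q_+-q_-}.$$
A common zero solves (1) and has $b>0$.

*Inequalities.* Since $0<f'<w$, we have $\mathbb Ef'^2<1$. Put $\alpha=\mathbb E[wu]$ and $\beta=\mathbb E[wu^2]$, which are both positive. Gaussian integration by parts and the identity $wh=u+bwu$ give
$$\mu\chi-\mathbb Eu=b\alpha+q\,\mathbb E[wu\kappa],\qquad \mu\alpha=b\beta+q\big(1-\mathbb E[w\kappa(2s^2-1)]\big).\tag4$$

Given $|h|$, the sign of $h$ has mean $\tau=\tanh(\mu|h|/q)$. As functions of $|h|$, $w$ decreases and $|u|\tau$ increases. Chebyshev's association inequality under the measure $w\,d\mathbb P/\chi$ therefore gives
$$\mathbb E[wu\kappa]<\mathbb E[w^2|u|\tau]\le\alpha/\chi .$$

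Next, $f'\le s^2/a$ gives $\chi=b+\mathbb Ef'\le b+a$, so $f'\le1/(a+b)\le1/\chi$. Hence $\kappa(2s^2-1)\le\kappa s^4\le s^2/\chi$, and
$$1-\mathbb E[w\kappa(2s^2-1)]\ge\beta/\chi .$$
Substituting both bounds in (4) yields $\mu\alpha^2>(\mu\chi-\mathbb Eu)\beta$. That is, $\chi-\alpha^2/\beta<1/\lambda$, which is (3) with $\nu=\alpha/\beta$. ∎

## 4. An approximate certificate

From now on $h\in\mathbb R^n$ has independent $N(\mu,q)$ coordinates, and $u,w,\rho$ are defined coordinatewise. We identify $w$ and $\rho$ with diagonal matrices. Since $\rho_i^2\le a^2+h_i^2$, we have $a\le\rho_i\le\log n$. The empirical means of $u_i,u_i^2,w_i,w_i^2,\rho_i$ are within $\tilde O(n^{-1/2})$ of their expectations.

**Lemma 5.** One can couple $W$ with a $\sigma$-field $\mathcal F$, an $\mathcal F$-measurable $h$, and a GOE matrix $W'$ independent of $\mathcal F$, so that the following holds. With
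$$\Lambda_0=\rho+\chi I,\qquad S_0=\Lambda_0-C,\qquad H=\Lambda_0-W',$$
there is a symmetric $R$ such that
$$|S_0u|=\tilde O(1),\qquad S_0=H+R+\tilde O(n^{-1/2}),\qquad \operatorname{rank}R=O(\log n),\qquad \|R\|\lesssim1 .\tag5$$

*Proof.* For $\lambda\le1$ take $W'=W$. For $\lambda>1$ we use Bolthausen's conditioning [15], with martingale increments as in [16].

For $t\in[0,q]$ and independent standard Gaussians $Z,Z'$, let
$$\psi(t)=\mathbb E\Big[\mathbb E\big[f(\mu+\sqrt t Z+\sqrt{q-t}\,Z')\mid Z\big]^2\Big].$$
By Hermite expansion, $\psi$ is convex and increasing, with
$$\psi(0)>0,\qquad \psi(q)=q,\qquad \psi'(0)=(\mathbb Ef')^2>0,\qquad \psi'(q)=\mathbb Ef'^2<1.$$
Set $q_0=0$, $q_j=\psi(q_{j-1})$ and $\gamma_j=(q_j-q_{j-1})^{1/2}$. Then $\gamma_{j+1}\gtrsim\gamma_j$ and $q_j\uparrow q$. Also $q-q_T\le n^{-2}$ for some $T=O(\log n)$.

Let $g_1,g_2,\dots$ be independent $N(0,I_n)$ vectors generating $\mathcal F$, and set $h=\mu\mathbf1+\sum_j\gamma_jg_j$. Define
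$$d_1=\mathbb Eu,\qquad d_{j+1}=\mathbb E[u\mid g_1,\dots,g_j]-\mathbb E[u\mid g_1,\dots,g_{j-1}].$$
In each coordinate, the variables $d_j/\gamma_j$ are orthonormal in $L^2$. Their fourth moments are bounded, because $f$ is Lipschitz and $\gamma_{j+1}\gtrsim\gamma_j$. So the Gram matrix of the vectors $d_j/(\gamma_j\sqrt n)$, $j\le T$, is $I+\tilde O(n^{-1/2})$.

Let $\phi_1,\dots,\phi_T$ be their Gram–Schmidt orthonormalization. Each $\phi_j$ depends only on $g_1,\dots,g_{j-1}$. Put $\Phi=[\phi_j]_{j\le T}$, $\Gamma=[g_j]_{j\le T}/\sqrt n$ and $\gamma=(\gamma_j)_{j\le T}$. Second-moment bounds give, up to errors $\tilde O(n^{-1/2})$,
$$u/\sqrt n\approx\Phi\gamma,\qquad (h-\mu\mathbf1)/\sqrt n\approx\Gamma\gamma,\qquad \Gamma^\top u/\sqrt n\approx(\mathbb Ef')\gamma.\tag6$$

Let $P_j=I-\sum_{l\le j}\phi_l\phi_l^\top$ and $P=P_T$. Define
$$W=PW'P+\frac1{\sqrt n}\sum_{j\le T}\Big(\phi_j(P_jg_j)^\top+(P_jg_j)\phi_j^\top+\sqrt2\langle g_j,\phi_j\rangle\phi_j\phi_j^\top\Big).$$
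Given $g_1,\dots,g_{j-1}$, the sum of $PW'P$ and the terms $j,\dots,T$ is GOE on the range of $P_{j-1}$. This follows by backward induction on $j$. So $W$ is GOE.

For $l\le j$, the variable $\langle g_j,\phi_l\rangle$ is standard Gaussian. Hence
$$W=PW'P+\Phi\Gamma^\top+\Gamma\Phi^\top+\tilde O(n^{-1/2}).\tag7$$
This gives the decomposition in (5). Finally, (1), (6) and (7) give
$$Cu=h+(\mathbb Ef')u+\tilde O(1)=\Lambda_0u+\tilde O(1).\qquad∎$$

## 5. Gaussian comparison

Let $\xi_1,\xi_2,\dots$ be independent $N(0,I_n/n)$ vectors, independent of everything above.

**Lemma 6.** Consider an $\mathcal F$-measurable family of pairs $(Y,\Psi)$. Suppose that $\Psi\in\mathbb R$ is bounded, and that $Y\in\mathbb R^{n\times k}$ has orthogonal columns $y_j$ and $\|Y\|_F^2\le n$. With very high probability given $\mathcal F$,
$$\inf\big[\Psi-\langle W',YY^\top\rangle\big]\ge\inf\Big[\Psi-2\sum_j|y_j|\langle\xi_j,y_j\rangle\Big]-\sqrt n\log n .$$

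*Proof.* For two such matrices $Y$ and $\bar Y$,
$$\|YY^\top-\bar Y\bar Y^\top\|_F^2\le\sum_j\|y_jy_j^\top-\bar y_j\bar y_j^\top\|_F^2\le2\sum_j\big||y_j|y_j-|\bar y_j|\bar y_j\big|^2 .$$
The first step drops the terms $-2\langle y_j,\bar y_l\rangle^2$ with $j\ne l$. In the second, the difference for one column is $(|y|^2-|\bar y|^2)^2+2(|y||\bar y|-\langle y,\bar y\rangle)^2\ge0$.

The Sudakov–Fernique inequality now compares the expected infima. Both infima are $O(\sqrt n)$-Lipschitz functions of standard Gaussians, so Gaussian concentration finishes the proof. ∎

Call $Y\in\mathbb R^{n\times k}$ a *$k$-frame* if $Y^\top Y=(n/k)I$.

**Lemma 7.** (i) With very high probability given a typical $\mathcal F$, we have $H\succeq-\varepsilon/2$.

(ii) Fix $k=k(n)\in[n^{2/5},n]$. Every $k$-frame $Y$ satisfies, with $x_i=|Y_i|-w_i$,
$$\langle H,YY^\top\rangle\ge\sum_i\rho_ix_i^2-4|x|\sqrt{n\varepsilon}-\tilde O(\sqrt n).\tag8$$

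*Proof.* For (i), apply Lemma 6 to single vectors with $|y|^2=n$. We have
$$2|y|\langle\xi,y\rangle\le\chi|y|^2+\langle\xi,y\rangle^2/\chi\le\chi|y|^2+(y^\top\rho y)(\xi^\top w\xi)/\chi ,$$
and $\xi^\top w\xi=\chi+\tilde O(n^{-1/2})$. So $H\succeq-\tilde O(n^{-1/2})$.

For (ii), let $\ell_i$ be the norm of the $i$th row of $\sqrt{n/k}\,[\xi_1,\dots,\xi_k]$. The comparison process is at most $2\sum_i\ell_i|Y_i|$. Since the $k\ell_i^2$ are independent chi-square variables with $k$ degrees of freedom,
$$\sum_i(\ell_i-1)^2\le4n/k,\qquad \sum_iw_i(\ell_i-1)\le\tfrac12\sum_iw_i(\ell_i^2-1)=\tilde O(\sqrt n).$$
Combine these with $\langle\Lambda_0,YY^\top\rangle-2\sum_i|Y_i|=\sum_i\rho_ix_i^2+\chi n-\sum_iw_i$. ∎

**Proposition 8** (quadratic growth). Every $X\in\mathcal E_n$ of rank at most $k=\lceil2\sqrt n\rceil$ satisfies
$$\langle S_0,X\rangle\ge\frac cn\|X-uu^\top\|_F^2-\tilde O(\sqrt n).\tag9$$

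*Proof for $\lambda>1$.* **Step 1: comparison.** Write $X=YY^\top$ with $Y\in\mathbb R^{n\times k}$, rotated so that $PY$ has orthogonal columns. Let $\hat u=\Phi\gamma/|\gamma|$. By (6), $u=\sqrt{nq}\,\hat u+\tilde O(1)$. Decompose
$$Y=\sqrt{nq}\,\hat u\theta^\top+V,\qquad \hat u^\top V=0,\qquad |\theta|^2\le1/q .$$
Then $PV=PY$, and (5) gives $\langle S_0,X\rangle=\langle S_0,VV^\top\rangle+\tilde O(\sqrt n)$.

Let $\Gamma_\perp=\Gamma O$, where the columns of $O$ are an orthonormal basis of $\gamma^\perp\subset\mathbb R^T$. This Gaussian matrix is independent of $h$. Each column $v_j$ of $V$ has $\Phi^\top v_j\perp\gamma$. Therefore
$$2\langle\Phi^\top v_j,\Gamma^\top v_j\rangle\le\chi|\Phi^\top v_j|^2+|\Gamma_\perp^\top v_j|^2/\chi .$$
Since $|\Phi^\top\xi_j|=\tilde O(n^{-1/2})$, we also have
$$2|Pv_j|\langle\xi_j,Pv_j\rangle\le\chi|Pv_j|^2+\langle\xi_j,v_j\rangle^2/\chi+\tilde O(n^{-1/2})|v_j|^2 .$$
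Finally, $\langle u,v_j\rangle=\tilde O(1)|v_j|$.

Put $U_j=[\Gamma_\perp,\xi_j]$. Use (7), and apply Lemma 6 to $PY$ with the penalty term of (9) included in $\Psi$. It then suffices to prove (9) with its left side replaced by $\sum_jQ_j(v_j)$, where
$$Q_j(v)=v^\top\rho v-\frac\lambda n\langle\mathbf1-\nu u,v\rangle^2-\frac1\chi|U_j^\top v|^2 .$$

Work in the variable $\rho^{1/2}v$. Uniformly in $j$ and up to errors $\tilde O(n^{-1/2})$, the columns of $w^{1/2}U_j/\sqrt\chi$ are orthonormal and orthogonal to $\sqrt{\lambda/n}\,w^{1/2}(\mathbf1-\nu u)$. By (3), this last vector has squared norm at most $1-c$. Projecting onto those columns gives $\beta_j\in\mathbb R^T$ with
$$Q_j(v_j)\ge c\,|v_j-wU_j\beta_j|^2-\tilde O(n^{-1/2})|v_j|^2 .$$

Let $\hat V$ have columns $wU_j\beta_j$. Put $\hat Y=u\theta^\top+\hat V$ and $\delta^2=\|Y-\hat Y\|_F^2/n$. We have shown that $\sum_jQ_j(v_j)\ge cn\delta^2-\tilde O(\sqrt n)$. It remains to prove $\|X-uu^\top\|_F\lesssim n\delta$. This is trivial for $\delta>1$, so assume $\delta\le1$.

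**Step 2: Gaussian rows cannot all have unit length.** We use Mendelson's small-ball method [17]. Let $\omega_i$ be the rows of $\Omega=\sqrt n\,[\Gamma_\perp,\xi_1,\dots,\xi_k]$. They are standard Gaussian and independent of $h$. Then
$$\hat Y_i=u_i\theta+w_iM\omega_i,$$
where $M$ consists of a $k\times(T-1)$ block followed by a diagonal block. Put
$$\Sigma=MM^\top,\qquad p_i=|\hat Y_i|^2-1,\qquad \mathcal D^2=(|\theta|^2-1)^2+\theta^\top\Sigma\theta+\operatorname{tr}\Sigma^2 .$$

For fixed $(\theta,M)$ and given $h_i$, the variable $p_i$ is a quadratic polynomial in Gaussians, with
$$\text{mean }\ u_i^2(|\theta|^2-1)+(1-u_i^2)(a^{-2}\operatorname{tr}\Sigma-1),\qquad \text{variance }\ 4u_i^2w_i^2\theta^\top\Sigma\theta+2w_i^4\operatorname{tr}\Sigma^2 .$$
The mean is affine in $u_i^2$. So its absolute value is at least $||\theta|^2-1|/4$ throughout one of the ranges $u_i^2\in[\frac14,\frac38]$ and $u_i^2\in[\frac58,\frac34]$. Both ranges have positive probability. Hypercontractivity and the Paley–Zygmund inequality give $\mathbb P(|p_i|\ge c\mathcal D)\ge c$.

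As $(\theta,M)$ varies, the function $(h_i,\omega_i)\mapsto p_i$ stays in a fixed linear space of dimension $O(kT+T^2)=o(n)$. So the sets $\{|p_i|\ge t\}$ form a class of VC dimension $o(n)$. By the uniform law of large numbers, simultaneously for all $(\theta,M)$, at least $c'n$ indices satisfy $|p_i|\ge c\mathcal D$.

On the other hand, all but $c'n/2$ indices satisfy $|Y_i-\hat Y_i|\lesssim\delta$. For these, $|p_i|\lesssim\delta$, because $|Y_i|=1$. Hence $\mathcal D\lesssim\delta$.

Since $\hat V=w\Omega M^\top$ and $\|w\Omega\|\lesssim\sqrt n$,
$$\|\hat Y\hat Y^\top-uu^\top\|_F\le n\big||\theta|^2-1\big|+2\sqrt n\,|\hat V\theta|+\|\hat V\hat V^\top\|_F\lesssim n\mathcal D .$$
Together with $\|X-\hat Y\hat Y^\top\|_F\lesssim n\delta$, this proves (9).

*Proof for $\lambda\le1$.* Now $u=0$ and $S_0=2I-C$. Take $Y$ with orthogonal columns $y_j$. Put $t_j=\langle\xi_j,y_j\rangle$ and $\hat y_j=\langle\mathbf1,y_j\rangle\mathbf1/n+t_j\xi_j$. After Lemma 6, column $j$ contributes
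$$2|y_j|^2-\frac\lambda n\langle\mathbf1,y_j\rangle^2-2|y_j|t_j\ \ge\ |y_j-\hat y_j|^2+(|y_j|-t_j)^2-\tilde O(n^{-1/2})|y_j|^2 .$$
Let $n\delta^2$ be the sum over $j$ of the two squares on the right. Again we may assume $\delta\le1$.

The matrix $[\hat y_j]$ has rows $\theta+M\omega_i$, where $\omega_i\sim N(0,I_k)$ and $M=\operatorname{diag}(t_j)/\sqrt n$. For fixed $(\theta,M)$, the variance of $p_i$ is at least $2\operatorname{tr}\Sigma^2$. So Step 2, with $\mathcal D^2=\operatorname{tr}\Sigma^2$, gives $\sum_jt_j^4\lesssim n^2\delta^2$. Hence
$$\|X\|_F^2=\sum_j|y_j|^4\lesssim\sum_jt_j^4+n^2\delta^4\lesssim n^2\delta^2.\qquad∎$$

## 6. The spectral edge of $H$

We give a direct proof of the edge estimates, because $\rho$ is unbounded.

**Lemma 9.** (i) For each fixed $L\ge1$, $N_H(L\varepsilon)\le KL^{3/2}n^{2/5}$, with $K$ independent of $L$.

(ii) For some fixed $L_0$, $N_H(L_0\varepsilon)\ge cn^{2/5}$.

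(iii) Fix $\eta\in(0,1]$ and let $G=(H+\eta)^{-1}$. Uniformly in $i\ne j$, we have $1/G_{ii}\le\rho_i+K\sqrt\eta$ and $G_{ji}/G_{ii}=\tilde O(n^{-1/2})$, with $K$ independent of $\eta$.

*Proof.* Condition on a typical $\mathcal F$ and work on the event $\mathcal A=\{H\succeq-\varepsilon/2\}$. For deterministic $\eta\in[\varepsilon,1]$, put
$$G=G(\eta)=(H+\eta)^{-1},\qquad m=\operatorname{tr}G/n,\qquad t=t(\eta)=\chi+\eta-m.$$
We first show that $|t|\asymp\sqrt\eta$.

Let $G^{(i)}$ be the resolvent of the minor of $H$ without index $i$. Let $c_i$ be the $i$th column of $W'$ without its diagonal entry. Schur's formula gives
$$1/G_{ii}=\rho_i+t-\zeta_i,\qquad \zeta_i=W'_{ii}+c_i^\top G^{(i)}c_i-m .$$
By interlacing, $0\le\operatorname{tr}G-\operatorname{tr}G^{(i)}\le2/\eta$. The Hanson–Wright inequality gives $\zeta_i=\tilde O(\sqrt{(1+m)/(n\eta)})$ with very high probability. Since $G_{ii}>0$ and $\min_i\rho_i\lesssim1$, it follows that $m\lesssim1$ and $\max_i|\zeta_i|=o(\sqrt\eta)$.

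Average the identity $G_{ii}=w_i-w_i^2(t-\zeta_i)+w_i^2(t-\zeta_i)^2G_{ii}$ over $i$. This gives
$$\eta=A+\frac1n\sum_iw_i^2\zeta_i+\tilde O(n^{-1/2}),\qquad A=\frac1n\sum_iw_i^2(t-\zeta_i)^2G_{ii}.$$
Since $G_{ii}\gtrsim w_i$ and $m\lesssim1$, we have $ct^2-o(\eta)\le A\le Kt^2+o(\eta)$.

The variable $W'_{ii}+c_i^\top G^{(i)}c_i-\operatorname{tr}G^{(i)}/n$ is centred given the minor. When taking its expectation, we may replace $\mathcal A$ by the same event for the minor. All moments on these events are polynomially bounded, so exceptional events contribute negligibly. Thus $\mathbb E[\zeta_i1_{\mathcal A}]=O(1/(n\eta))=o(\eta)$, and therefore $\mathbb E[t^21_{\mathcal A}]\asymp\eta$.

On $\mathcal A$, we have $m=\operatorname{tr}F(H)/n$ with $F(x)=1/\max(x+\eta,\eta/2)$. By the Gaussian Poincaré inequality, this function has variance at most
$$2n^{-3}\,\mathbb E\operatorname{tr}F'(H)^2\lesssim n^{-2}\eta^{-3}=o(\eta).$$
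Hence $|t|\asymp\sqrt\eta$ with probability tending to one.

This proves the first bound in (iii). The second holds because $(G_{ji}/G_{ii})_{j\ne i}=G^{(i)}c_i$ is Gaussian given the minor, with variances $O(1/(n\eta^2))$.

Next, $t'(\eta)=1+\operatorname{tr}G(\eta)^2/n$ decreases in $\eta$, and $G(\eta)\preceq3G(2\eta)$. The bound $t(2\eta)-t(\eta)\lesssim\sqrt\eta$ therefore gives
$$\operatorname{tr}G(\eta)^2\lesssim n\eta^{-1/2}\qquad(\eta\le 1/2).\tag{10}$$
Since $N_H(\eta)\le4\eta^2\operatorname{tr}G(\eta)^2$, this proves (i).

For a large fixed $L$, we have $|t(L\varepsilon)|-|t(\varepsilon)|\ge\sqrt\varepsilon$. Hence $\operatorname{tr}G(\varepsilon)^2\gtrsim n\varepsilon^{-1/2}$. Splitting the spectrum at $L_0\varepsilon$ gives
$$\operatorname{tr}G(\varepsilon)^2\le4\varepsilon^{-2}N_H(L_0\varepsilon)+4\operatorname{tr}G(L_0\varepsilon)^2 .$$
By (10), part (ii) follows for $L_0$ large. ∎

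## 7. The true certificate

Put $D=\Lambda^*-\Lambda_0=S^*-S_0$ and $B=\Lambda^*+(\|C\|+1)I$. Both are diagonal, with entries $D_i$ and $B_i\ge1$. Since $0\preceq S^*\preceq B$, every matrix $Y$ satisfies
$$\|B^{-1/2}S^*Y\|_F^2\le\langle S^*,YY^\top\rangle.\tag{11}$$
The same holds for principal minors.

**Lemma 10.** We have $\mathrm{SDP}(C)=\operatorname{tr}\Lambda_0+O(n\varepsilon)$, and
$$\Big|\sum_iD_iw_i^2\Big|\lesssim n\varepsilon,\qquad\sum_i\frac{D_i^2}{\rho_i+|D_i|}\lesssim n\varepsilon,\qquad\sum_i|D_i|\lesssim n\sqrt\varepsilon .\tag{12}$$

*Proof.* By Lemma 9(ii) and (5), there is a $k$-frame $V$, for a deterministic $k\asymp n^{2/5}$, whose columns lie in $\ker R$ and in the spectral subspace $\{H\le L_0\varepsilon\}$. It satisfies $\|S_0V\|_F\lesssim\varepsilon\sqrt n$ and $\langle H,VV^\top\rangle\lesssim n\varepsilon$. The proof of (8) applies to this $k$, with $4$ replaced by another constant. So $\sum_i\rho_i(|V_i|-w_i)^2\lesssim n\varepsilon$.

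Rescale the rows of $V$ to have lengths $w_i$, choosing any direction for a zero row. The result $V'$ satisfies $\|\rho^{1/2}(V'-V)\|_F^2\lesssim n\varepsilon$. Since $\|w^{1/2}S_0w^{1/2}\|\lesssim1$,
$$|\langle S_0,V'V'^\top\rangle|\lesssim n\varepsilon,\qquad\|w^{1/2}S_0V'\|_F^2\lesssim n\varepsilon .$$
The matrix $Y^0=[u,\ aV']$ has unit rows, and by (5) it satisfies the same two bounds. Therefore $\mathrm{SDP}(C)\ge\operatorname{tr}\Lambda_0-O(n\varepsilon)$. Proposition 8, applied to $X^*$, gives the matching upper bound.

It follows that $0\le a^2\langle S^*,V'V'^\top\rangle\le\langle S^*,Y^0Y^{0\top}\rangle\lesssim n\varepsilon$. This gives the first bound in (12).

The second follows from $DY^0=S^*Y^0-S_0Y^0$, inequality (11), and $B_i\lesssim\rho_i+|D_i|$. The third follows from the second by Cauchy–Schwarz, since $\sum_i\rho_i\lesssim n$. ∎

A coordinate with $\Lambda_i^*$ near $\chi$ could create a small eigenvalue. The bounds (12) allow about $n^{3/5}$ such coordinates, which is too many. A leave-one-out argument removes almost all of them.

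**Lemma 11.** $\Lambda_i^*\ge\chi+a^2/8$ for all but $n^{1/5}$ indices $i$.

*Proof.* It suffices to consider $i$ with $\Lambda^*_i\le2$. For these, $S^*_{ii}\le3$. Fix a small $\eta>0$, let $G=(H+\eta)^{-1}$, and put $y=y^{(i)}=Ge_i/G_{ii}$. By Lemma 9(iii), $y_i=1$ and all other entries of $y$ are $\tilde O(n^{-1/2})$. We bound $y^\top S^*y$ from both sides.

*Upper bound.* We have $y^\top Hy\le1/G_{ii}\le\rho_i+K\sqrt\eta$. By (12), $y^\top Dy=D_i+o(1)$. Also
$$\sum_i|y^{(i)\top}Ry^{(i)}|\le\max_iG_{ii}^{-2}\operatorname{tr}(G|R|G)=\tilde O(1).$$
So for all but $n^{1/5}$ indices,
$$y^\top S^*y\le\Lambda_i^*-\chi+K\sqrt\eta+o(1).\tag{13}$$
For these indices, $y^\top By\le y^\top S^*y+K|y|^2=\tilde O(1)$.

*Lower bound.* Delete row and column $i$ from $C$, and let $(X^\circ,S^\circ)$ be the optimal pair of the smaller SDP. Let $S'$ be the corresponding minor of $S^*$. The matrix $D^\circ=S'-S^\circ$ is diagonal.

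Testing the smaller SDP on the minor of $X^*$ shows that its value is at least $\mathrm{SDP}(C)-2\Lambda_i^*+C_{ii}$. This has two consequences. First, using (11) for the minor,
$$\sum_{j\ne i}(D_j^\circ)^2/B_j\le\langle S',X^\circ\rangle=\operatorname{tr}D^\circ\le S^*_{ii}\le3.\tag{14}$$
Second, $X^\circ\oplus1\in\mathcal E_n$ has value at least $\mathrm{SDP}(C)-6$. By Proposition 8 and Lemma 10, it is within $O(n^{4/5})$ of $uu^\top$ in Frobenius norm.

Let $\tilde X$ be $X^\circ$ with its top eigencomponent removed. By Weyl's inequality, $\|\tilde X\|\lesssim n^{4/5}$ and $\operatorname{tr}\tilde X\ge(a^2-o(1))n$.

The deleted off-diagonal column $g\sim N(\lambda\mathbf1/n,I/n)$ of $C$ is independent of $\tilde X$. Put $v=\tilde Xg$ and $\sigma=g^\top\tilde Xg$. Gaussian concentration gives, simultaneously for all $i$,
$$\sqrt\sigma\ge\sqrt{\operatorname{tr}\tilde X/n}-\tilde O\Big(\sqrt{\|\tilde X\|/n}\Big),\qquad\|v\|_\infty=\tilde O\Big(\sqrt{\|\tilde X\|/n}\Big).$$
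The second bound uses $|\tilde Xe_j|^2\le\|\tilde X\|$. So for our indices, $\sigma\ge a^2/2$ and $\|v\|_\infty=\tilde O(n^{-1/10})$.

We have $S^\circ v=0$ and $vv^\top\preceq\sigma X^\circ$. Extend $v$ by $v_i=0$. Then (14) gives $v^\top S^*v\le3\sigma$, and
$$|y^\top S^*v+\sigma|=\Big|\sum_{j\ne i}y_jD_j^\circ v_j\Big|\le\sqrt{3\,y^\top By}\ \|v\|_\infty=o(1).$$
Cauchy–Schwarz for the form $S^*$ now gives
$$y^\top S^*y\ge\frac{(\sigma-o(1))^2}{3\sigma}\ge\frac{a^2}7.$$
Compare this with (13), taking $\eta$ small. ∎

**Proposition 12.** $N_{S^*}(\varepsilon)\lesssim n^{2/5}$.

*Proof.* Let $L$ be a large constant. The implied constants below do not depend on it. By Lemma 9(i), choose a deterministic $k\asymp L^{3/2}n^{2/5}$ with $k\ge n^{2/5}$ and $k\ge4N_H(L\varepsilon)$. Suppose that $N_{S^*}(\varepsilon)\ge2k$.

Let $J$ be the exceptional set of Lemma 11. Since $|J|+\operatorname{rank}R\le k$, there is a $k$-frame $Y$ with
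$$RY=0,\qquad Y_i=0\ \ (i\in J),\qquad\langle S^*,YY^\top\rangle\le n\varepsilon .$$

Let $\tilde D$ equal $D$ outside $J$ and vanish on $J$. Since $|D_i|\lesssim\log n$ on $J$, the bounds (12) hold for $\tilde D$. Put $\tilde\rho_i=\rho_i+\tilde D_i$. Then $\tilde\rho_i\ge a^2/8$ for every $i$.

Let $\mathcal I=\{i:\tilde D_i<-\rho_i/2\}$. By (12), $|\mathcal I|\lesssim n\varepsilon$. On $\mathcal I$ we have $|\tilde D_i|w_i\le1$. Outside $\mathcal I$ we have $\tilde\rho_i\ge(\rho_i+|\tilde D_i|)/3$. Therefore
$$\sum_i\tilde D_i^2w_i^2/\tilde\rho_i\lesssim n\varepsilon.\tag{15}$$

Put $x_i=|Y_i|-w_i$ and $d^2=\sum_i\tilde\rho_ix_i^2$. By (5), (8), (12) and (15),
$$2n\varepsilon\ge\langle H,YY^\top\rangle+\sum_i\tilde D_i(w_i+x_i)^2\ge d^2-O(d\sqrt{n\varepsilon})-O(n\varepsilon).$$
Hence $d^2\lesssim n\varepsilon$.

Write $Y=Y'+Y''$, where $Y''$ keeps exactly the rows in $\mathcal I$. On $\mathcal I$ we have $B_i\lesssim\tilde\rho_i\le\rho_i$. So $\|B^{1/2}Y''\|_F^2\lesssim|\mathcal I|+d^2\lesssim n\varepsilon$. It follows that
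$$\langle S^*,Y'Y'^\top\rangle\lesssim n\varepsilon,\qquad|\langle R,Y'Y'^\top\rangle|=|\langle R,Y''Y''^\top\rangle|\lesssim n\varepsilon .$$
Also, by (12), (15), and the bound $|\tilde D_i|\le3\tilde\rho_i$ outside $\mathcal I$,
$$|\langle D,Y'Y'^\top\rangle|=\Big|\sum_{i\notin\mathcal I}\tilde D_i(w_i+x_i)^2\Big|\lesssim n\varepsilon+|\mathcal I|+d\sqrt{n\varepsilon}+d^2\lesssim n\varepsilon .$$
By (5), we conclude that $\langle H,Y'Y'^\top\rangle\lesssim n\varepsilon$.

But $Y'Y'^\top\preceq(n/k)I$, its trace is at least $n/2$, and $H\succeq-\varepsilon/2$. Therefore
$$\langle H,Y'Y'^\top\rangle\ge L\varepsilon\Big(\frac n2-\frac nkN_H(L\varepsilon)\Big)-\frac{n\varepsilon}2\ge\Big(\frac L4-\frac12\Big)n\varepsilon .$$
This is a contradiction for $L$ large. ∎

## 8. Proofs of Theorem 1 and Corollary 2

By Proposition 12, $\sigma_{k+1}>n^{-2/5}$ for some $k\lesssim n^{2/5}$. Also $\Delta\le2\|C\|\lesssim1$. Theorem 3 gives (a). Since global maximizers are SOCPs, it also gives $\operatorname{rank}X^*\lesssim n^{2/5}$.

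Now let $Y$ be an SOCP for any $r\ge2$, and put $X=YY^\top$. By (a), $\operatorname{rank}X\lesssim\bar r$, so Proposition 8 applies. By (2) with $k=0$, the optimality gap of $X$ is $O(n/r)$; for $r=2$ this is trivial. Lemma 10 then gives $\langle S_0,X\rangle\lesssim n/\bar r$.

The matrix $X-uu^\top$ has trace $(a^2+o(1))n$ and rank at most $\operatorname{rank}X+1$. Therefore
$$\frac n{\bar r}\lesssim\frac n{\operatorname{rank}X}\lesssim\frac{\|X-uu^\top\|_F^2}n\lesssim\langle S_0,X\rangle+\tilde O(\sqrt n)\lesssim\frac n{\bar r}.$$
Moreover $\langle S_0,X\rangle=n\mathcal P(\lambda)-\langle C,X\rangle+\tilde O(\sqrt n)$. These errors are negligible, because $n/\bar r\ge n^{3/5}$. This proves (c), and taking $r=n$ proves (b). None of the events used depends on $r$. ∎

For the corollary, (c) and the Davis–Kahan theorem give $v=\pm u/|u|+O(\bar r^{-1/2})$. The coordinates of $u$ are independent copies of $f(h)$. This variable has mean $\mu/\lambda$, second moment $q$, the same sign as $h$, and no atom at zero. Both limits follow from the law of large numbers. ∎

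**Scope.** Theorem 1 concerns fixed $\lambda$ and Gaussian noise. Below rank $cn^{2/5}$, it does not decide whether $(\mathrm{BM}_r)$ has local maxima below its own global maximum. It also remains open whether rank $O(n^{2/5})$ suffices for $C_0+W$ with an arbitrary deterministic $C_0$ of bounded norm. By Theorem 3, this would follow from the analogue of Proposition 12.
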